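\documentclass{amsart}
\usepackage{amssymb,amsmath,mathtools,mathrsfs,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\X}{\mathbf{X}}

\begin{document}

\title[Continuity of the Lyapunov spectrum for rough SPDEs]{Continuity of the Lyapunov spectrum of rough stochastic partial differential equations}
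\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Lyapunov exponent of a linear parabolic rough equation with compact semigroup is jointly continuous in the drift, the diffusion operators and the covariance of the driving Gaussian noise. The correlations of the noise need only decay logarithmically. In particular, the result covers fractional Brownian motion and gives continuity in the Hurst parameter. No irreducibility, non-degeneracy, domination or invertibility is assumed. It follows that hyperbolicity of an equilibrium is an open and dense property, that weak noise preserves the dimension of its unstable manifold, and that Galerkin and Wong--Zakai approximations recover the whole spectrum. The theorem is a case of a general one for Banach space cocycles that depend analytically on a Gaussian noise. It fails for non-Gaussian noise with the same covariance.
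\end{abstract}

\maketitle

\section{Introduction}

In \cite{GVR25}, Ghani Varzaneh and Riedel developed a local dynamical theory for the rough partial differential equations (RPDEs) of \cite{GH19,GHT21},
\begin{equation}\label{eq:nonlinear}
\d Z_t=AZ_t\,\d t+f(Z_t)\,\d t+g(Z_t)\circ\d\X_t ,
\end{equation}
where $\X$ is a Gaussian rough path. They attach Lyapunov exponents to a stationary point and construct stable, unstable and center manifolds according to the signs of these exponents. The approach has since been carried over to non-autonomous and to singular equations \cite{BGS25,GV26}. If $f(0)=0$ and $g(0)=0$, the exponents at zero are those of
\begin{equation}\label{eq:linear}
\d Z_t=AZ_t\,\d t+FZ_t\,\d t+GZ_t\circ\d\X_t,\qquad F=Df(0),\quad G=Dg(0).
\end{equation}

To use this theory one has to locate the exponents, and they are rarely explicit. It is shown in \cite[Section 4.2]{GVR25} that the top exponent is negative if the semigroup is exponentially stable and $F,G$ are small. This is an instance of upper semicontinuity, which comes from subadditivity. Subadditivity gives no lower bounds. It does not tell us whether an unstable equilibrium stays unstable under weak noise, whether a positive exponent survives a small change of the model, or whether a finite-dimensional approximation will detect it. All three questions ask whether the Lyapunov spectrum is \emph{continuous}. \smallskip

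Continuity is delicate already for matrices, and it fails in general \cite{Kif82,Boc02}. For independent invertible matrices it was proved under irreducibility by Furstenberg and Kifer \cite{FK83} and by Hennion \cite{Hen84}. Irreducibility was removed, for compactly supported laws, by Bocker and Viana \cite{BV17} in dimension two and by Avila, Eskin and Viana \cite{AEV23} in every finite dimension. The introduction of \cite{AEV23} shows by example that this theorem breaks down for non-invertible matrices. The result of \cite{DG25} for non-invertible and unbounded independent matrices again requires a form of irreducibility. In infinite dimensions, exponents can collapse to $-\infty$ under arbitrarily small perturbations \cite{GTQ21}. Positive results there rely on invariant cones or domination, following Ruelle \cite{Rue79}, or concern a special non-degenerate random perturbation \cite{FGQ19}. The solution operators of \eqref{eq:linear} fall outside all of these settings. They are compact, their norms are unbounded, they may share invariant subspaces, and for fractional noise they are neither independent nor Markovian. \smallskip

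Our main result, Theorem \ref{thm:main}, says that continuity nevertheless holds. List the exponents of \eqref{eq:linear} with multiplicity as $\mu_1\geq\mu_2\geq\dots$, and suppose that $A$ generates a compact semigroup. \emph{Then each $\mu_k\in[-\infty,\infty)$ is a jointly continuous function of $F$, $G$ and the covariance of $X$.} The operators may be unbounded of any subcritical order. The noise ranges over a class defined by the usual condition for a Gaussian rough path lift and a logarithmic decay of correlations. For a non-compact semigroup, the conclusion holds for every exponent above $\lim_k\mu_k$. To our knowledge, the theorem is new for ordinary differential equations driven by fractional Brownian motion, and also for partial differential equations driven by Brownian motion. The three questions above are answered in Corollaries \ref{cor:open} and \ref{cor:small} and Example \ref{ex:galerkin}.

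Theorem \ref{thm:main} is derived from Theorem \ref{thm:abstract}, which concerns general cocycles over Gaussian noise and does not involve rough paths. That theorem also applies at certain random stationary points, cf.\ Example \ref{ex:ns}. We make no claim about arbitrary random stationary points of \eqref{eq:nonlinear}, where the linearization need not be analytic in the noise. \smallskip

The architecture of the proof comes from quasi-periodic Schr\"odinger operators. There, Goldstein and Schlag \cite{GS01} combined deviation estimates for subharmonic functions with their avalanche principle, and Duarte and Klein \cite{DK16} turned this into a general route from uniform deviation estimates to continuity. The difficulty is to obtain such estimates without independence or irreducibility. We do this by moving the noise in \emph{complex} Cameron--Martin directions. A Cameron--Martin path of bounded norm is small on most of a long time interval. As a consequence, the subadditive upper bound remains valid on complex discs whose radius tends to infinity (Lemma \ref{lem:upper}). On such discs, a subharmonic function that comes close to its upper bound with probability $\frac12$ must do so with very high probability (Proposition \ref{prop:cartan}). This step uses localization to one-dimensional needles, as in the dimension-free sublevel set estimates of Carbery and Wright \cite{CW01} and Nazarov, Sodin and Volberg \cite{NSV03}. The deviation estimate and the lower bound on the exponents are then proved together, by induction on dyadic time scales.

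\subsection*{Notation and basic definitions}

We write $a\lesssim b$ for an inequality up to a constant, and $x^\pm=\max\{\pm x,0\}$. Let $\B$ be a separable Banach space and $T\in\cL(\B)$. The approximation numbers of $T$ are
\[
a_k(T)\coloneqq\inf\{\|T-R\|:\operatorname{rank}R<k\}.
\]
Antisymmetrization is a projection of norm at most one on the $k$-fold projective tensor power of $\B$. Its range is denoted by $\Lambda^k\B$, the image of $x_1\otimes\dots\otimes x_k$ by $x_1\wedge\dots\wedge x_k$, and the restriction of $T^{\otimes k}$ by $\Lambda^kT$. We put $\Lambda^0T=1$.

Let $\theta$ be an ergodic measure-preserving map of $(\Omega,\P)$. Let $\psi\colon\Omega\to\cL(\B)$ be strongly measurable with $\E\log^+\|\psi\|<\infty$, and set $\psi^N_\omega\coloneqq\psi_{\theta^{N-1}\omega}\cdots\psi_\omega$. By Kingman's theorem, the limits
\[
L_k(\psi)\coloneqq\lim_{N\to\infty}\frac1N\log\|\Lambda^k\psi^N_\omega\|\in[-\infty,\infty)
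\]
exist and are constant almost surely. The \emph{Lyapunov exponents} are $\mu_k\coloneqq L_k-L_{k-1}$, with $\mu_k\coloneqq-\infty$ if $L_k=-\infty$. By Lemma \ref{lem:ext} below, $\mu_k=\lim_NN^{-1}\log a_k(\psi^N)$. So the exponents decrease to a limit $\mu_\infty$. The same lemma shows that they do not change when a real cocycle is complexified.

If $\psi$ is compact, the Multiplicative Ergodic Theorem \cite{GTQ15,GVR23} says that $\mu_\infty=-\infty$ and that the finite $\mu_k$ are the growth rates on the Oseledets spaces, repeated according to their dimensions. These are the exponents of \cite{GVR25}.

\subsection*{Review on linear rough equations}

For rough paths we follow \cite{FH20}. Given $\X=(X,\mathbb X)\in\mathscr C^\gamma([0,1],\R^n)$, we write $X_{s,t}=X_t-X_s$ and $\varrho(\X)\coloneqq1+\|X\|_\gamma+\|\mathbb X\|_{2\gamma}$. The following is in force whenever we discuss \eqref{eq:linear}.

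\begin{assumption}\label{ass:eq}
Let $\frac13<\gamma<\frac12$, $0\leq\eta<\gamma$, $0\leq\sigma<1$ and $\alpha\in\R$. The spaces $(\B_\beta,|\cdot|_\beta)_{\beta\in\R}$ form a monotone family of interpolation spaces \cite[Definition 2.1]{GHT21}. On them, $A$ generates a strongly continuous semigroup with
\[
|S_tx|_{\beta+\vartheta}\lesssim t^{-\vartheta}|x|_\beta,\qquad |S_tx-x|_\beta\lesssim t^\vartheta|x|_{\beta+\vartheta}\qquad(0<t\leq1,\ 0\leq\vartheta\leq1).
\]
\end{assumption}

Let $\mathcal P$ be the Banach space of pairs $(F,G)$, where $F\in\cL(\B_\alpha,\B_{\alpha-\sigma})$ and $G\in\cL(\B_{\alpha-j\gamma},\B^n_{\alpha-j\gamma-\eta})$ for $j=0,1,2$. The space $\mathcal D_\beta$ of controlled paths on $[s,t]\subset[0,1]$ consists of the pairs $(Z,Z')$ with
\[
Z\in C(\B_\beta),\qquad Z'\in C(\B^n_{\beta-\gamma})\cap C^\gamma(\B^n_{\beta-2\gamma}),\qquad Z^\#\in C_2^\gamma(\B_{\beta-\gamma})\cap C_2^{2\gamma}(\B_{\beta-2\gamma}),
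\]
where $Z^\#_{u,v}=Z_v-Z_u-Z'_uX_{u,v}$. For $(Y,Y')\in\mathcal D^n_{\alpha-\eta}$, the rough convolution $I_t=\int_s^tS_{t-u}Y_u\circ\d\X_u$ is the limit of the sums $\sum_{[u,v]}S_{t-u}(Y_uX_{u,v}+Y'_u\mathbb X_{u,v})$. By \cite[Theorem 4.5]{GHT21} and \cite[Section 1]{GVR25},
\begin{equation}\label{eq:conv}
\begin{split}
|I_t|_\alpha&\lesssim\varrho(\X)(t-s)^{\gamma-\eta}\|(Y,Y')\|_{\mathcal D_{\alpha-\eta}},\\
\|(I,Y)\|_{\mathcal D_\alpha}&\lesssim\varrho(\X)\big(|Y_s|_{\alpha-\eta}+|Y'_s|_{\alpha-\eta-\gamma}+(t-s)^{\gamma-\eta}\|(Y,Y')\|_{\mathcal D_{\alpha-\eta}}\big).
\end{split}
\end{equation}
Let $U(F,G,\X)\in\cL(\B_\alpha)$ be the map $Z_0\mapsto Z_1$ for the mild solution of \eqref{eq:linear}. We collect its standard properties.

\begin{proposition}\label{prop:det}
The following holds, also after complexifying $\B_\beta$ and $\mathcal P$.
\begin{itemize}
\item[(i)] There is $p_0\geq1$ with $\log^+\|U(F,G,\X)\|\leq C\varrho(\X)^{p_0}$, where $C$ is uniform on bounded subsets of $\mathcal P$.
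\item[(ii)] In operator norm, $U$ is jointly continuous, and it is holomorphic in $(F,G)$.
\item[(iii)] If $S_t$ is compact for $t>0$, then $U(F,G,\X)$ is compact.
\end{itemize}
\end{proposition}

\begin{proof}
On $[s,t]$ the equation reads $(Z,Z')=(S_{\cdot-s}Z_s,0)+\mathcal K(Z,Z')$, where
\[
\mathcal K(Z,Z')\coloneqq\Big(\int_s^\cdot S_{\cdot-u}FZ_u\,\d u+\int_s^\cdot S_{\cdot-u}GZ_u\circ\d\X_u,\ GZ\Big).
\]
Put $\nu=\min\{1-\sigma,1-2\gamma,\gamma-\eta\}$. By \eqref{eq:conv} and the semigroup bounds, $\|\mathcal K\|\leq C\varrho(\X)$ on $\mathcal D_\alpha$. On the invariant subspace $\{Z_s=0,Z'_s=0\}$, the norm is at most $C\varrho(\X)(t-s)^\nu$. This subspace contains the range of $\mathcal K^2$. So if $C\varrho(\X)(t-s)^\nu\leq\frac12$, the series $\sum_j\mathcal K^j$ converges and has norm $\lesssim\varrho(\X)^2$. Composing $\lesssim\varrho(\X)^{1/\nu}$ such steps proves (i) with $p_0=1+1/\nu$.

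Since $\mathcal K$ is linear in $(F,G)$, the series also gives holomorphy. By Cauchy's estimate, $U$ is Lipschitz in $(F,G)$, uniformly on bounded sets of $(F,G,\X)$. The stability estimate of \cite[Section 5]{GHT21} states that the solution is locally Lipschitz in $\X$, uniformly over bounded initial values. This proves (ii).

Finally, the first bound in \eqref{eq:conv} gives $|Z_1-S_\delta Z_{1-\delta}|_\alpha\lesssim\delta^\nu|Z_0|_\alpha$. In the situation of (iii), $U$ is therefore a norm limit of compact operators.
\end{proof}

\section{A Gaussian Cartan estimate}

The aim of this section is a deviation estimate for functions on a Gaussian space that are subharmonic along complex Cameron--Martin lines. We begin with one variable.

\begin{lemma}\label{lem:1d}
Let $R\geq16$, and let $w\leq0$ be subharmonic on $\{|z|<R\}$ with $w(0)\geq-1$. If $\nu$ is a probability measure on $\R$ with density at most one, then
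\[
\nu\{x:|x|\leq\sqrt R,\ w(x)<-3-t\}\leq8R^{\frac12-\frac t8}\qquad(t>0).
\]
\end{lemma}

\begin{proof}
By the Riesz decomposition, $-w=P+\int\Gamma(\cdot,\zeta)\,\lambda(\d\zeta)$. Here $P\geq0$ is harmonic, $\lambda$ is a positive measure, and $\Gamma$ is the Green function of the disc, so that
\[
0\leq\Gamma(z,\zeta)\leq\log\frac{2R}{|z-\zeta|},\qquad\Gamma(0,\zeta)=\log\frac R{|\zeta|}.
\]
Let $O=\{|\zeta|<2\sqrt R\}$ and $J(z)=\int_O\Gamma(z,\zeta)\,\lambda(\d\zeta)$. From $w(0)\geq-1$ we get
\[
m\coloneqq\lambda(O)\leq\frac1{\log(\sqrt R/2)}\leq\frac4{\log R}.
\]
The remaining part of $-w$ is non-negative and harmonic on $O$, and it is at most $1$ at the origin. By Harnack's inequality it is at most $3$ on $\{|z|\leq\sqrt R\}$. So it suffices to bound the measure of $\{J>t\}$, and we may assume $m>0$. Since $\int|x-\zeta|^{-1/2}\nu(\d x)\leq5$ for all $\zeta\in\C$, Jensen's inequality gives
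\[
\int_{|x|\leq\sqrt R}e^{J(x)/2m}\,\nu(\d x)\leq\frac1m\int_O\int\Big(\frac{2R}{|x-\zeta|}\Big)^{1/2}\nu(\d x)\,\lambda(\d\zeta)\leq8\sqrt R .
\]
Markov's inequality and $e^{-t/2m}\leq R^{-t/8}$ finish the proof.
\end{proof}

To pass to many variables we use two known results.
\begin{itemize}
\item \emph{Localization} \cite[Theorems 1 and 2]{FG04}. Let $Q\subset\R^d$ be compact and convex, and let $f_1,f_2\colon Q\to\R$ be upper semicontinuous. Consider the log-concave probability measures $\nu$ on $Q$ with $\int f_1\,\d\nu\geq0$. If there is one, the supremum of $\int f_2\,\d\nu$ over them is attained at a Dirac mass or at a measure with log-affine density on a segment.
\item \emph{Log-concave laws on the line} \cite[Lemmas 5.5 and 5.7]{LV07}. A log-concave law with mean $\bar x$ and standard deviation $s>0$ has density at most $1/s$. For $t\geq1$, it gives mass at most $e^{1-t}$ to $\{|x-\bar x|>ts\}$.
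\end{itemize}

By a \emph{Gaussian space} $(\Omega,\cH,\P)$ we mean a separable Fr\'echet space $\Omega$ with a centered Gaussian measure $\P$ and Cameron--Martin space $\cH$.

\begin{proposition}\label{prop:cartan}
Let $u$ be a Borel function on a Gaussian space, and let $D>0$ and $R\geq16$. Let $\mathcal G$ be a Borel set with $\P(\mathcal G)\geq\frac12$. Suppose that for every $\omega\in\mathcal G$ and every unit vector $h\in\cH$ there is a subharmonic function $v$ on $\{|z|<R\}$ with
\[
v(x)=u(\omega+xh)\ \text{ for }x\in(-R,R),\qquad v\leq D,\qquad v(0)\geq-D .
\]
Then, for every $q\geq1$,
\[
\P(|u|>30qD)\leq 8R^{-q}+e^{4-\sqrt R}\leq C_qR^{-q}.
\]
\end{proposition}

\begin{proof}
Put $\mathcal E=\{|u|>30qD\}$ and $\beta=8R^{-q}+e^{4-\sqrt R}$. Note that $\mathcal E\cap\mathcal G=\emptyset$.

Expand $\omega=\sum_i\xi_ie_i$, where $(e_i)$ is an orthonormal basis of $\cH$ and the $\xi_i$ are independent standard normal variables. By reverse martingale convergence and the zero-one law, $\P(\mathcal G\mid\xi_i,\ i>d)\to\P(\mathcal G)$ almost surely as $d\to\infty$. It therefore suffices to prove the following on each affine space $y+\operatorname{span}(e_1,\dots,e_d)\cong\R^d$: if the section of $\mathcal G$ has standard Gaussian measure greater than $\frac14$, then the section of $\mathcal E$ has measure at most $\beta$.

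Suppose not. Choose compact subsets $\mathcal G'$ and $\mathcal E'$ of the two sections, of measure greater than $\frac14$ and $\beta$, and a closed ball $Q$ containing both. Let $\varphi$ be the Gaussian density. The functions
\[
f_1=(\mathbf 1_{\mathcal G'}-\tfrac14)\varphi,\qquad f_2=(\mathbf 1_{\mathcal E'}-\beta)\varphi
\]
are upper semicontinuous and have positive Lebesgue integrals over $Q$. Take the extremal measure given by localization, multiply it by $\varphi$ and normalize. The result is a probability measure $\nu$ with
\[
\nu(\mathcal G')\geq\tfrac14,\qquad\nu(\mathcal E')>\beta .
\]
It is not a Dirac mass, because the two sets are disjoint. So in the arc length coordinate $x$ on a line, $\nu$ is a normal law of variance one conditioned to an interval. It is log-concave, and its standard deviation satisfies $0<s\leq1$ by the Brascamp--Lieb inequality.

By Chebyshev's inequality, some point $x_0$ of $\mathcal G'$ on this line is within distance $3s$ of the mean. Let $v$ be the subharmonic function belonging to this point and to the direction of the line. Under $\nu$, the variable $x'=(x-x_0)/s$ has density at most one, and $\nu(|x'|>\sqrt R)\leq e^{4-\sqrt R}$. Since $s\leq1$, Lemma \ref{lem:1d} applies to $w(z)=(v(sz)-D)/2D$. With $t=8q+4$, it shows that
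\[
-(16q+13)D\leq u\leq D
\]
outside a set of $\nu$-measure at most $\beta$. This contradicts $\nu(\mathcal E')>\beta$.
\end{proof}

\section{Cocycles over Gaussian noise}

In this section we prove the abstract continuity theorem. We first need two facts from linear algebra. Estimates of this kind are well known, cf.\ \cite{GTQ15,GS01}; we include proofs because our operators act on Banach spaces and are not invertible. Set $d_0(T)=1$ and
\[
d_k(T)\coloneqq\sup\big\{|\det(\phi_i(Tx_j))_{i,j\leq k}|:\ |x_j|_\B\leq1,\ |\phi_i|_{\B^*}\leq1\big\}.
\]

\begin{lemma}\label{lem:ext}
With constants depending only on $k\geq1$:
\begin{itemize}
\item[(i)] the numbers $\|\Lambda^kT\|$, $d_k(T)$ and $a_1(T)\cdots a_k(T)$ are comparable;
\item[(ii)] $a_2(\Lambda^kT)\,\|\Lambda^kT\|\lesssim\|\Lambda^{k-1}T\|\,\|\Lambda^{k+1}T\|$.
\end{itemize}
\end{lemma}

\begin{proof}
The unit ball of $\Lambda^k\B$ is the closed convex hull of the wedges of vectors of norm at most one. Testing against $\phi_1\otimes\dots\otimes\phi_k$ gives $d_k\leq k!\|\Lambda^kT\|$. Expanding $Tx_1,\dots,Tx_k$ in an Auerbach basis of their span gives $\|\Lambda^kT\|\leq d_k$. So (i) follows from
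\[
a_{k+1}d_k\leq d_{k+1}\leq(k+1)^2a_{k+1}d_k .
\]
For the left inequality, suppose that $\Phi=(\phi_i(Tx_j))_{i,j\leq k}$ is invertible, and put $Ry=\sum_{i,j}(\Phi^{-1})_{ji}\phi_i(Ty)\,Tx_j$. By Schur's formula, $\det\Phi\cdot\phi((T-R)y)$ is the determinant of order $k+1$ obtained by adjoining $\phi$ and $y$. Hence $|\det\Phi|\,\|T-R\|\leq d_{k+1}$.

For the right inequality, let $R$ have rank at most $k$. Given $x_1,\dots,x_{k+1}$, choose $x=\sum c_jx_j$ with $Rx=0$ and $\max|c_j|=1$. Replacing a suitable $x_j$ by $x$ preserves the modulus of the determinant. As $|Tx|\leq(k+1)\|T-R\|$, expansion along that column gives the claim.

For (ii), choose $R$ of rank at most $k$ with $\|T-R\|\leq2a_{k+1}$. Then $\Lambda^kR$ has rank at most one. Writing $R=T-(T-R)$ and expanding wedges, we obtain
\[
\|\Lambda^kT-\Lambda^kR\|\leq\sum_{j=1}^k\binom kj\|\Lambda^{k-j}T\|\,\|T-R\|^j\lesssim a_1\cdots a_{k-1}a_{k+1}.
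\]
Now use (i).
\end{proof}

The next lemma is the avalanche principle for four factors.

\begin{lemma}\label{lem:ap}
Let $T_0,\dots,T_3\in\cL(\B)$ satisfy $a_2(T_i)\leq\delta\|T_i\|$, where $0<\delta\leq1$. Then, with an absolute constant $C$,
\[
\|T_3T_2T_1T_0\|\,\|T_1\|\,\|T_2\|\geq\prod_{i=0}^2\|T_{i+1}T_i\|-C\delta\,\|T_0\|\,\|T_1\|^2\,\|T_2\|^2\,\|T_3\| .
\]
\end{lemma}

\begin{proof}
By homogeneity we may assume $\|T_i\|=1$. For operators $y\mapsto\phi_i(y)x_i$ of rank at most one, the left side and the product on the right both equal $\prod_{i=0}^2|x_{i+1}|\,|\phi_i|\,|\phi_{i+1}(x_i)|$. Each $T_i$ is within $2\delta$ of such an operator, and both expressions are Lipschitz on bounded sets.
\end{proof}

We now introduce the class of cocycles to which the theorem applies.

\begin{definition}\label{def:gc}
Let $(\Omega,\cH,\P)$ be a Gaussian space with an ergodic measure-preserving Borel map $\theta$, and let $\B$ be a complex separable Banach space. Let $M,p\geq1$ and $\kappa>0$. A strongly Borel measurable map $\psi\colon\Omega\to\cL(\B)$ is a \emph{Gaussian cocycle of type $(M,p,\kappa)$} if there are seminorms $([\cdot]_j)_{j\geq0}$ on $\cH$, a random variable $K\geq0$ with $\E K^2\leq M$, and a Borel set $\Omega_0$ of full measure with the following properties.
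\begin{itemize}
\item[(G1)] If $|h|_\cH\leq1$, then $[h]_j\leq M$ for all $j$, and
\[
\sum_{j<N}[h]_j^2\leq MN(\log N)^{-\kappa}\qquad(N\geq2).
\]
\item[(G2)] For $\omega\in\Omega_0$, $h\in\cH$ and $j\geq0$, the map $\R\ni x\mapsto\psi_{\theta^j(\omega+xh)}$ extends to an entire function $\Psi_j\colon\C\to\cL(\B)$ with
\[
\log^+\|\Psi_j(z)\|\leq K(\theta^j\omega)\,(1+|z|[h]_j)^p .
\]
\end{itemize}
We write $\psi_{(m)}\to\psi$ if these are Gaussian cocycles of one common type, possibly on different spaces, and $\|\Lambda^k\psi_{(m)}^N\|$ converges in law to $\|\Lambda^k\psi^N\|$ for every fixed $k$ and $N$.
\end{definition}

In applications, $[h]_j$ is the size of $h$ on the time interval $[j,j+1]$. If $\psi$ is a Gaussian cocycle and $b\in\R$, then so is $e^{-b}\Lambda^k\psi$, with $K$ replaced by $kK+|b|$ and the same $p$ and $\kappa$. Moreover, (G2) with $h=0$ gives
\begin{equation}\label{eq:L2}
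\big\|\log^+\|\psi^N\|\,\big\|_{L^2(\Omega)}\leq\sqrt M\,N .
\end{equation}
This provides the uniform integrability used below. We put
\[
R_N\coloneqq(\log N)^{\kappa/8p},\qquad\Psi^N(z)\coloneqq\Psi_{N-1}(z)\cdots\Psi_0(z),
\]
and we call $N$ \emph{dyadic} if it is a power of two.

\begin{lemma}\label{lem:upper}
Let $\psi_{(m)}\to\psi$, let $b\geq L_k(\psi)$ be real, and let $\epsilon>0$. There are $m_0$ and $N_0$ such that the following holds for $\psi_{(m)}$ whenever $m\geq m_0$ and $N\geq N_0$ is dyadic. There is a random variable $V\geq0$ with $\E V\leq\epsilon N$ and
\[
\log\|\Lambda^k\Psi^N(z)\|-Nb\leq V(\omega)\qquad\text{for all }\omega\in\Omega_0,\ |h|_\cH\leq1,\ |z|\leq R_N .
\]
In particular, $\limsup_mL_k(\psi_{(m)})\leq L_k(\psi)$.
\end{lemma}

\begin{proof}
Passing to $e^{-b}\Lambda^k\psi$, we may assume $k=1$ and $b=0$. Then $N^{-1}\E\log^+\|\psi^N\|\to0$. Fix a dyadic $n_0$ with $1+\E\log^+\|\psi^{n_0}\|<\epsilon n_0/3$. By convergence in law and \eqref{eq:L2}, the same inequality holds for $\psi_{(m)}$ when $m\geq m_0$. From now on we work with such a cocycle.

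Split $\{0,\dots,N-1\}$ into consecutive blocks $I_i$ of length $n_0$. Let $P_i(z)$ be the ordered product of the $\Psi_j(z)$ with $j\in I_i$, and put
\[
K_i=\sum_{j\in I_i}K(\theta^j\omega),\qquad\delta_i=\max_{j\in I_i}[h]_j .
\]
Then $\log^+\|P_i(z)\|\leq K_i(1+|z|\delta_i)^p$. By the Schwarz lemma,
\[
\|P_i(z)-P_i(0)\|\leq2|z|\delta_i\exp(2^pK_i)\qquad\text{if }|z|\delta_i\leq1 .
\]
Let $T>0$ and $\tau=\frac12\exp(-2^pT)$. For $|z|\leq R_N$ we obtain
\[
\log^+\|P_i(z)\|\leq
\begin{cases}
1+\log^+\|P_i(0)\|&\text{if }|z|\delta_i\leq\tau\text{ and }K_i\leq T,\\
2^pK_i^2/T&\text{if }|z|\delta_i\leq\tau\text{ and }K_i>T,\\
\tau^{-1}R_N(1+MR_N)^pK_i\delta_i&\text{if }|z|\delta_i>\tau .
\end{cases}
\]
Sum over $i$, and apply the Cauchy--Schwarz inequality and (G1) to $\sum_iK_i\delta_i$. This bounds $\log\|\Psi^N(z)\|$ by
\[
V\coloneqq\sum_i\Big(1+\log^+\|P_i(0)\|+\frac{2^pK_i^2}T\Big)+\frac{R_N(1+MR_N)^p}\tau\Big(\frac{MN}{(\log N)^\kappa}\sum_iK_i^2\Big)^{1/2},
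\]
which depends on neither $h$ nor $z$. We have $\E\sum_iK_i^2\leq Mn_0N$, and $R_N(1+MR_N)^p\leq(2M)^p(\log N)^{\kappa/4}$ for $N\geq3$. Therefore
\[
\frac{\E V}N\leq\frac\epsilon3+\frac{2^pMn_0}T+\frac{(2M)^pM\sqrt{n_0}}{\tau(\log N)^{\kappa/4}} .
\]
Choose first $T$ and then $N_0$ large. For the last assertion, take $z=0$ and let $N\to\infty$.
\end{proof}

The following proposition is the core of the paper.

\begin{proposition}\label{prop:lower}
If $\psi_{(m)}\to\psi$ and $\mu_k(\psi)>\mu_{k+1}(\psi)$, then $L_k(\psi_{(m)})\to L_k(\psi)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:upper}, only the lower bound is in question. The numbers $b_{k-1}\coloneqq L_{k-1}(\psi)$ and $b_k\coloneqq L_k(\psi)$ are finite. By the gap assumption, we can choose a real $b_{k+1}\geq L_{k+1}(\psi)$ with
\[
20a\coloneqq2b_k-b_{k-1}-b_{k+1}>0 .
\]
Let $q=\max\{1,32p/\kappa\}$, so that $R_N^{-q}\leq(\log N)^{-4}$. Fix $\epsilon>0$ with $420q\epsilon<a$. Suppressing $m$ from the notation, define
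\[
u^l_N\coloneqq\log\|\Lambda^l\psi^N_{(m)}\|-Nb_l\quad(|l-k|\leq1),\qquad v_N\coloneqq\max\{u_N^k,-aN\},\qquad\ell_N\coloneqq\frac{\E v_N}N .
\]
Take $m_0$ and $N_0$ from Lemma \ref{lem:upper} for all three values of $l$, with $N_0$ dyadic and $R_{N_0}\geq16$. Below, $m\geq m_0$ and $N\geq N_0$ is dyadic. Constants $C$ do not depend on $m$, $N$ or $N_0$.

\smallskip
\emph{Step 1: deviations.} We claim that
\begin{align}
\P(u_N^{k\pm1}\geq aN)&\leq C(\log N)^{-4},\label{eq:dev1}\\
\P(|u_N^k|\geq aN)&\leq C(\log N)^{-4}\qquad\text{provided }\ell_N\geq-5\epsilon .\label{eq:dev2}
\end{align}
To prove \eqref{eq:dev2}, let $V$ be the majorant from Lemma \ref{lem:upper}. Since $v_N^+\leq V$, we have $\E v_N^-=\E v_N^+-N\ell_N\leq6\epsilon N$. Put $D=14\epsilon N$. By Markov's inequality, the set $\mathcal G=\Omega_0\cap\{V+v_N^-\leq D\}$ has probability at least $\frac12$. For $\omega\in\mathcal G$ and $|h|_\cH=1$, the function
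\[
z\mapsto\max\{\log\|\Lambda^k\Psi^N(z)\|-Nb_k,\,-aN\}
\]
is subharmonic and extends $x\mapsto v_N(\omega+xh)$. It is at most $D$ on $\{|z|<R_N\}$ and at least $-D$ at zero. Proposition \ref{prop:cartan} gives
\[
\P(|v_N|>420q\epsilon N)\leq C(\log N)^{-4}.
\]
Off this event $|v_N|<aN$, and hence $v_N=u_N^k$. This proves \eqref{eq:dev2}. For \eqref{eq:dev1}, apply the same argument to $(u_N^{k\pm1})^+$, which has no negative part.

\smallskip
\emph{Step 2: doubling the scale.} We claim that, after enlarging $N_0$,
\begin{equation}\label{eq:rec}
\ell_{2N}-\ell_{4N}\leq\tfrac12(\ell_N-\ell_{2N})+C(\log N)^{-2}\qquad\text{provided }\ell_N,\ell_{2N}\geq-5\epsilon .
\end{equation}
By Step 1 and stationarity, outside an event of probability at most $C(\log N)^{-4}$ we have
\begin{equation}\label{eq:good}
|u^k_N\circ\theta^{iN}|<aN,\quad u_N^{k\pm1}\circ\theta^{iN}<aN\quad(0\leq i\leq3),\qquad|u^k_{2N}\circ\theta^{iN}|<2aN\quad(0\leq i\leq2).
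\end{equation}
Suppose that \eqref{eq:good} holds at $\omega$. Let $T_i$ be the value of $e^{-Nb_k}\Lambda^k\psi_{(m)}^N$ at $\theta^{iN}\omega$. By Lemma \ref{lem:ext}(ii),
\[
\frac{a_2(T_i)}{\|T_i\|}\leq C\exp\big((u_N^{k-1}+u_N^{k+1}-2u_N^k)(\theta^{iN}\omega)-20aN\big)\leq Ce^{-16aN}.
\]
In Lemma \ref{lem:ap}, the product on the right is at least $e^{-6aN}$, while the error term is at most $Ce^{-10aN}$. For large $N_0$, the error is thus at most half of the product. Take logarithms, and note that $v_{4N}\geq u_{4N}^k$ and that the truncation is inactive in \eqref{eq:good}. We find that
\[
W\coloneqq v_{4N}+v_N\circ\theta^N+v_N\circ\theta^{2N}-\sum_{i=0}^2v_{2N}\circ\theta^{iN}\geq-\log2
\]
whenever \eqref{eq:good} holds. On all of $\Omega$ we have $W\geq-6aN-\sum_iv_{2N}^+\circ\theta^{iN}$, so $\|W^-\|_{L^2}\leq CN$ by \eqref{eq:L2}. The Cauchy--Schwarz inequality on the exceptional event now yields
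\[
N(4\ell_{4N}+2\ell_N-6\ell_{2N})=\E W\geq-\log2-CN(\log N)^{-2}.
\]
This is \eqref{eq:rec}.

\smallskip
\emph{Step 3: induction.} Put $N_i=2^iN_0$, and let $e_i=C(\log N_i)^{-2}$ be the error in \eqref{eq:rec}. Enlarge $N_0$ so that $\sum_ie_i\leq\epsilon$. For the limit cocycle $\psi$, the analogue of $\ell_N$ tends to zero. Enlarging first $N_0$ and then $m_0$, we may therefore assume
\[
|\ell_{N_0}|<\epsilon,\qquad|\ell_{N_1}|<\epsilon\qquad\text{for all }m\geq m_0 .
\]
Suppose that $\ell_{N_i}\geq-5\epsilon$ for all $i\leq r+1$, and put $x_i=\ell_{N_i}-\ell_{N_{i+1}}$. By \eqref{eq:rec}, $x_{i+1}\leq\frac12x_i+e_i$ for $i\leq r$. Hence
\[
\ell_{N_{r+2}}=\ell_{N_1}-\sum_{i=1}^{r+1}x_i\geq-\epsilon-x_0^+-2\sum_ie_i\geq-5\epsilon .
\]
By induction, $\ell_{N_i}\geq-5\epsilon$ for all $i$. On the other hand, $\ell_{N_i}\to\max\{L_k(\psi_{(m)})-b_k,-a\}$. Since $5\epsilon<a$, we conclude that $L_k(\psi_{(m)})\geq b_k-5\epsilon$ for all $m\geq m_0$.
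\end{proof}

It remains to remove the gap assumption.

\begin{theorem}\label{thm:abstract}
Let $\psi_{(m)}\to\psi$ in the sense of Definition \ref{def:gc}. Then $\mu_k(\psi_{(m)})\to\mu_k(\psi)$ whenever $\mu_k(\psi)>\mu_\infty(\psi)$ or $\mu_k(\psi)=-\infty$. If $\psi$ is compact, this covers every $k$.
\end{theorem}

\begin{proof}
If $\mu_k(\psi)=-\infty$, then $k\mu_k(\psi_{(m)})\leq L_k(\psi_{(m)})\to-\infty$ by Lemma \ref{lem:upper}.

Now let $\mu\coloneqq\mu_k(\psi)>\mu_\infty(\psi)$. The indices $l$ with $\mu_l(\psi)=\mu$ form a finite block $\{i+1,\dots,j\}$. By Proposition \ref{prop:lower}, and since $L_0=0$, the numbers $L_i(\psi_{(m)})$ and $L_j(\psi_{(m)})$ converge to the finite values $L_i(\psi)$ and $L_j(\psi)$. Upper semicontinuity of $L_{i+1}$ and $L_{j-1}$ then gives
\[
\limsup_m\mu_{i+1}(\psi_{(m)})\leq\mu\leq\liminf_m\mu_j(\psi_{(m)}).
\]
Since $\mu_j\leq\mu_k\leq\mu_{i+1}$ for every cocycle, the claim follows.
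\end{proof}

\section{Lyapunov exponents, invariant manifolds, and instability}

We return to equation \eqref{eq:linear} and specify the noise.

\begin{assumption}\label{ass:noise}
Fix $1\leq\rho<\frac1{2\gamma}$ and $M_0,\kappa_0>0$. The process $X=(X^1,\dots,X^n)$ is continuous, centered and Gaussian, with $X_0=0$, stationary increments and independent components. For each $i$:
\begin{itemize}
\item[(N1)] the covariance of $X^i$ has two-dimensional $\rho$-variation at most $M_0|t-s|^{1/\rho}$ on $[s,t]^2$ whenever $|t-s|\leq1$;
\item[(N2)] $|\E[X^i_{0,s}X^i_{j,j+t}]|\leq M_0(\log(2+j))^{-\kappa_0}$ for all $s,t\in[0,1]$ and all integers $j\geq0$.
\end{itemize}
\end{assumption}

Let $\mathcal N$ be the set of laws of such processes, with the topology of pointwise convergence of covariances. It is metrizable, because (N1) makes the covariances equicontinuous.

\begin{remark}\label{rem:fbm}
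Let $\gamma<H_0\leq H_1<1$ and $\rho=\max\{1,\frac1{2H_0}\}$. The fractional Brownian motions with $H\in[H_0,H_1]$ satisfy Assumption \ref{ass:noise} with common constants. For $H\leq\frac12$, (N1) is \cite[Theorem 10.9]{FH20}. For $H\geq\frac12$ the increments are positively correlated, so the $1$-variation on $[s,t]^2$ equals $|t-s|^{2H}$. The left side of (N2) is $\lesssim(1+j)^{2H_1-2}$.
\end{remark}

We realize $X$ on $\Omega=\{\omega\in C([0,\infty),\R^n):\omega_0=0\}$, with the shift $\theta\omega=\omega_{1+\cdot}-\omega_1$. This linear map preserves $\P$, so it is a contraction of $\cH$. By (N2) it is mixing. Under (N1), the following facts hold by \cite[Theorem 10.4, Proposition 11.2, Theorem 11.5]{FH20}, with constants that are uniform over $\mathcal N$.
\begin{itemize}
\item[(a)] On $[0,1]$, $X$ has a canonical lift $\X(\omega)$. For every $\gamma'\in[\gamma,\frac1{2\rho})$, its $\gamma'$-H\"older rough path norm has moments of all orders.
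\item[(b)] For $h\in\cH$ and $[s,t]\subset[0,1]$, one has $\|h\|_{\rho\text{-var};[s,t]}\lesssim|h|_\cH|t-s|^{1/2\rho}$.
\item[(c)] On a set $\Omega_1$ of full measure, $\X(\omega+h)$ equals the translated rough path $T_h\X(\omega)$ for all $h\in\cH$ simultaneously.
\end{itemize}
The cocycle generated by \eqref{eq:linear} is $\psi_\omega=U(F,G,\X(\omega))$. We denote its exponents by $\mu_k(F,G,X)$.

\begin{lemma}\label{lem:verify}
The complexification of $\psi$ is a Gaussian cocycle. Its type can be chosen uniformly for $X\in\mathcal N$ and $(F,G)$ in a bounded subset of $\mathcal P$.
\end{lemma}

\begin{proof}
Put $r=\frac1{2\gamma}>\rho$ and
\[
[h]_0\coloneqq\sup_{0\leq s<t\leq1}\frac{\|h\|_{r\text{-var};[s,t]}}{|t-s|^\gamma},\qquad[h]_j\coloneqq[\theta^jh]_0 .
\]
Let $|h|_\cH\leq1$ and $\vartheta=1-\rho/r\in(0,1)$. Interpolating between (b) and the supremum norm gives
\begin{equation}\label{eq:interp}
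[h]_j\lesssim\sup_{t\in[0,1]}|h_{j,j+t}|^\vartheta\lesssim1 .
\end{equation}
Fix a component $i$ and arbitrary times $t_j\in[0,1]$. We have $h^i_{j,j+t_j}=\E[\xi X^i_{j,j+t_j}]$ for one random variable $\xi$ with $\E\xi^2\leq1$. So $\sum_{j<N}|h^i_{j,j+t_j}|^2$ is at most the largest eigenvalue of the covariance matrix of $(X^i_{j,j+t_j})_{j<N}$. Bound this eigenvalue by the largest absolute row sum, and optimize over the $t_j$. By (N2),
\begin{equation}\label{eq:gram}
\sum_{j<N}\sup_{t\in[0,1]}|h^i_{j,j+t}|^2\leq2M_0\sum_{j<N}(\log(2+j))^{-\kappa_0}\lesssim N(\log N)^{-\kappa_0}.
\end{equation}
Together with \eqref{eq:interp} and Jensen's inequality, this proves (G1) with $\kappa=\vartheta\kappa_0$.

We turn to (G2). Since $\frac1r+\gamma=3\gamma>1$, Young integration extends $\X$ to a rough path $(\X,h)$ over $\R^{2n}$. The Young estimate gives
\[
\varrho((\X,h))\lesssim\varrho(\X)(1+[h]_0)^2 .
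\]
For $\omega\in\Omega_0\coloneqq\bigcap_j\theta^{-j}\Omega_1$ define
\[
\Psi_j(z)\coloneqq U\big(F,(G,zG),(\X(\theta^j\omega),\theta^jh)\big).
\]
This function is entire by Proposition \ref{prop:det}(ii). For real $z$, its equation has the same remainders and compensated Riemann sums as \eqref{eq:linear} driven by $T_{z\theta^jh}\X(\theta^j\omega)$. So $\Psi_j(z)=\psi_{\theta^j(\omega+zh)}$ by (c). For complex $z\neq0$, the same comparison shows that $\Psi_j(z)$ is unchanged if we replace $zG$ by $\frac z{|z|}G$ and $h$ by $|z|h$. Proposition \ref{prop:det}(i) then yields
\[
\log^+\|\Psi_j(z)\|\leq C\varrho(\X(\theta^j\omega))^{p_0}(1+|z|[h]_j)^{2p_0}.
\]
By (a), the variable $K=C\varrho(\X)^{p_0}$ is uniformly bounded in $L^2$.
\end{proof}

\begin{lemma}\label{lem:law}
If $X_{(m)}\to X$ in $\mathcal N$, then for every $N$ the laws of $(\X\circ\theta^j)_{j<N}$ converge weakly on $\mathscr C^\gamma([0,1],\R^n)^N$.
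\end{lemma}

\begin{proof}
This is a standard argument, cf.\ \cite[Chapter 15]{FV10}. Tightness follows from (a) with $\gamma'>\gamma$, so we only need the finite-dimensional distributions. The increments, the entries $\mathbb X^{ii}_{s,t}=\frac12(X^i_{s,t})^2$, and the Riemann sums for $\mathbb X^{il}_{s,t}$ with $i\neq l$ are polynomials in finitely many Gaussian variables. They therefore converge jointly in law.

It remains to see that the Riemann sums converge in $L^2$ uniformly over $\mathcal N$. Take two partitions of mesh at most $\delta$, and let $Y$ be the difference of the two step approximations of $X^i$. The covariance of $Y$ has $\rho$-variation at most $4M_0$ and is pointwise $\lesssim\delta^{1/\rho}$. For $\rho<\rho'<2$, its $\rho'$-variation is therefore $\lesssim\delta^{1/\rho-1/\rho'}$. By the two-dimensional Young inequality \cite[Section 10.2]{FH20}, the same bound holds for the second moment of the difference of the two Riemann sums.
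\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Let Assumptions \ref{ass:eq} and \ref{ass:noise} hold. If $S_t$ is compact for $t>0$, then for every $k\geq1$ the map
\[
\mathcal P\times\mathcal N\to[-\infty,\infty),\qquad(F,G,X)\mapsto\mu_k(F,G,X),
\]
is continuous. Without compactness, it is continuous at every point where $\mu_k>\mu_\infty$ or $\mu_k=-\infty$. In particular, for fractional Brownian motion these statements hold jointly in $(F,G,H)\in\mathcal P\times(\gamma,1)$.
\end{theorem}

\begin{proof}
Take a convergent sequence in $\mathcal P\times\mathcal N$. By Lemma \ref{lem:verify}, the associated cocycles are Gaussian cocycles of a common type. By Proposition \ref{prop:det}(ii), $\|\Lambda^k\psi^N\|$ is a continuous function of $(F,G)$ and $(\X\circ\theta^j)_{j<N}$. So it converges in law by Lemma \ref{lem:law}. Now apply Theorem \ref{thm:abstract}, Proposition \ref{prop:det}(iii) and Remark \ref{rem:fbm}.
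\end{proof}

\subsection{Invariant manifolds}

For the rest of this section, let $S_t$ be compact for $t>0$. Call $(F,G,X)$ \emph{hyperbolic} if no exponent vanishes. Its \emph{index} is the number of $k$ with $\mu_k>0$, which is finite. Suppose that \eqref{eq:linear} is the linearization at zero of an equation \eqref{eq:nonlinear} satisfying the hypotheses of \cite[Section 4.1]{GVR25}. Then the index is the dimension of the local unstable manifold constructed there, and a non-trivial center manifold arises when hyperbolicity fails.

\begin{corollary}\label{cor:open}
The hyperbolic triples form an open and dense subset of $\mathcal P\times\mathcal N$, on which the index is locally constant. Every continuous path joining two triples of different index contains a triple with a zero exponent.
\end{corollary}

\begin{proof}
A triple is hyperbolic of index $i$ exactly when $\mu_i>0>\mu_{i+1}$, where $\mu_0\coloneqq\infty$. By Theorem \ref{thm:main} this is an open condition. The last claim follows by connectedness. Density holds because replacing $F$ by $F+c\operatorname{id}$ adds $c$ to each of the countably many exponents.
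\end{proof}

\subsection{Instability}

For $G=0$, equation \eqref{eq:linear} defines a compact semigroup, whose generator we denote by $A+F$. Its Lyapunov exponents $r_1\geq r_2\geq\dots$ are the real parts of the eigenvalues of $A+F$, repeated according to algebraic multiplicity and followed by $-\infty$ if there are only finitely many.

\begin{corollary}\label{cor:small}
For every $k$, one has $\mu_k(F,G,X)\to r_k$ as $G\to0$. In particular, if $A+F$ has an eigenvalue with positive real part, then $\mu_1(F,G,X)>0$ for all small $G$. If $A+F$ has no eigenvalue on the imaginary axis, then $(F,G,X)$ is hyperbolic for all small $G$, and its index is the number of unstable eigenvalues.
\end{corollary}

\begin{proof}
This is Theorem \ref{thm:main} at the point $(F,0,X)$.
\end{proof}

\begin{remark}
If $r_k>-\infty$, then $\mu_k(F,sG,X)$ is finite for all $s\in\R$ outside a closed polar set. Indeed, $s\mapsto L_k(F,sG,X)$ is the decreasing limit, along dyadic $N$, of the subharmonic functions $N^{-1}\E\log\|\Lambda^k\psi^N\|$ of $s\in\C$, and it is finite at $s=0$. The exceptional set is closed by Theorem \ref{thm:main}. We do not decide whether it is always empty.
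\end{remark}

\section{Applications}

We give some equations and approximation schemes covered by our results, and then discuss their limits.

\begin{example}[Reaction--diffusion systems]
On the torus $\mathbb T^d$, consider the system
\[
\d u=(\Delta u+b(x)\cdot\nabla u+c(x)u)\,\d t+\sum_{i=1}^ng_i(x)(1-\Delta)^\eta u\circ\d\mathbf B^{H,i}_t
\]
for an $\R^l$-valued function $u$, with smooth matrix coefficients and $0\leq\eta<\frac12$. Take the Bessel potential spaces $\B_\beta=H_p^{2\beta}(\mathbb T^d;\R^l)$ with $1<p<\infty$, and $\sigma=\frac12$. Any $\gamma$ with $\max\{\eta,\frac13\}<\gamma<\min\{H,\frac12\}$ is admissible. So all exponents are jointly continuous in $b,c,g_i\in C^\infty$ and $H\in(\max\{\eta,\frac13\},1)$. The $g_i$ need not commute, and they may vanish on open sets or act on a single component.
\end{example}

\begin{example}[Galerkin approximation]\label{ex:galerkin}
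Let $A\leq0$ be self-adjoint with compact resolvent on an infinite-dimensional Hilbert space, and let $|x|_\beta=|(1-A)^\beta x|$. Let $\Pi_m$ be the projection onto the first $m$ eigenvectors. Then the $k$-th exponent of the $m$-dimensional system
\[
\d Z=AZ\,\d t+\Pi_mFZ\,\d t+\Pi_mGZ\circ\d\X
\]
converges to $\mu_k(F,G,X)$ for every $k$.

To see this, increase $\sigma$ and $\eta$ slightly. Then $F$ and $G$ become compact operators, and so $(\Pi_mF\Pi_m,\Pi_mG\Pi_m)\to(F,G)$ in $\mathcal P$. The cocycle with these coefficients is the direct sum of the Galerkin cocycle and of $S_1$ restricted to $\ker\Pi_m$. The exponents of the second summand tend to $-\infty$ as $m\to\infty$, so the claim follows from Theorem \ref{thm:main}.
\end{example}

\begin{example}[Wong--Zakai approximation]
Let $X$ be a fractional Brownian motion with $H>\gamma$. For $0<\delta\leq1$, put $X^\delta_t=\delta^{-1}\int_0^\delta X_{r,r+t}\,\d r$. This process is $C^1$, and its covariance converges to that of $X$ as $\delta\to0$.

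Condition (N2) holds uniformly in $\delta$ by averaging. For (N1) with $|t-s|\geq\delta$, use Minkowski's inequality and the bound for $X$ on $[s,t+\delta]^2$. For $|t-s|<\delta$, the $1$-variation is at most $\delta^{2H-2}|t-s|^2\leq|t-s|^{2H}$. Hence, if the semigroup is compact, every exponent of the random PDE $\dot Z=(A+F)Z+GZ\,\dot X^\delta$ converges to the corresponding exponent of \eqref{eq:linear}. By joint continuity, this limit and the Galerkin limit may be taken simultaneously, at arbitrary relative speeds.
\end{example}

\begin{example}[A random stationary point]\label{ex:ns}
Consider the Navier--Stokes equation on $\mathbb T^2$ for a vorticity $w$ of mean zero with velocity $v[w]$,
\[
\d w=(\Delta w-v[w]\cdot\nabla w)\,\d t+s\sum_{i=1}^ne_i\,\d B^{H,i}_t ,\qquad 0<H<1 .
\]
Here the $e_i$ are eigenfunctions of $\Delta$ with a common eigenvalue $-\lambda<0$. The nonlinearity vanishes on their span. So $s\sum_i\xi^i_te_i$ is a stationary solution, where $\xi^i$ is the stationary solution of $\d\xi^i=-\lambda\xi^i\,\d t+\d B^{H,i}$. The linearization along it is
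\[
\dot\zeta=\Delta\zeta+s\sum_i\xi^i_tF_i\zeta,\qquad F_i\zeta=-v[e_i]\cdot\nabla\zeta-v[\zeta]\cdot\nabla e_i,\qquad F_i\in\cL(L^2,H^{-1}).
\]

Take the path space of $\xi$ as the Gaussian space, and put $[h]_j=\sup_{[j,j+1]}|h|$. The covariance of $\xi$ is $O(t^{2H-2})$ by \cite{CKM03}. So the shift is mixing, and (G1) follows as in \eqref{eq:gram}. Picard iteration in $L^2$ contracts on time intervals of length $c(1+|s|[\xi]_0)^{-2}$, also for complex $\xi$. This gives (G2) with $p=2$, as well as norm continuity in $s$. Compactness follows as in Proposition \ref{prop:det}. By Theorem \ref{thm:abstract}, every Lyapunov exponent of this stationary solution is continuous in the forcing amplitude $s$.
\end{example}

\begin{example}[Gaussianity cannot be dropped]
The following is a continuous-time version of Kifer's example \cite{Kif82}. On $\R^2$, let $A=\operatorname{diag}(1,-3)$, $F=0$ and $G=\frac\pi2J-A$, where $J$ is the rotation by $\frac\pi2$. Let $\dot X_t=\chi_{\lfloor t+\tau\rfloor}$, where the $\chi_j$ are independent Bernoulli variables with mean $\delta\in(0,1)$, and $\tau$ is independent and uniform on $[0,1]$. This process satisfies all of Assumption \ref{ass:noise} except that it is not centered Gaussian. Its mean and covariance tend to zero as $\delta\to0$.

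Over each step, the solution is multiplied either by $e^A$ or by $J$. A coordinate vector therefore stays on the two axes, and in the long run it spends half of the steps of the first kind on each. So $\mu_1=-(1-\delta)\to-1$, whereas $\mu_1=1$ without noise. For the Gaussian noise with the same mean and covariance, we absorb the mean into $F$, and Theorem \ref{thm:main} gives $\mu_1\to1$.
\end{example}

\begin{remark}
Continuity in Theorem \ref{thm:main} cannot be improved to H\"older continuity, even for Brownian noise in the plane. For the balanced two-dimensional system with coupling $\epsilon$ analyzed in \cite{CGG19}, the top exponent approaches its limit at the rate $1/\log(1/\epsilon)$.
\end{remark}

\end{document}
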